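\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{wide,label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\II}{\mathrm{II}}
\newcommand{\m}{\mathsf m}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title[Non-uniqueness of the blow-up profile]{Non-uniqueness of the blow-up profile for the 5D energy-critical wave equation}
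\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite time type II blow-up solutions of the 5D focusing energy-critical wave equation whose single bubble has no limiting shape. After rescaling, the bubble follows a closed curve of sign-changing stationary states, periodically in the logarithm of the time to blow-up. This curve contains a continuum of states, no two of which are related by a symmetry of the equation. Hence the soliton resolution conjecture with fixed profiles fails at a finite time singularity. The earlier counterexamples, due to Chen, Holmer and Shen, are global in time. The proof combines a corrected energy functional for excited states, introduced by Yuan, with an averaged local decay estimate and a control problem on a conformal orbit.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
This article concerns the equation
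\begin{equation}\label{wave}
\partial_t^2u-\Delta u-f(u)=0,\qquad x\in\R^5,\qquad f(u)=|u|^{\frac43}u,
\end{equation}
which is locally well-posed for $\vec u=(u,\partial_tu)$ in $\HH=\dot H^1\times L^2$, see \cite{KM}. A \emph{type II blow-up solution} ceases to exist in finite time while remaining bounded in $\HH$. Using time reversal, we place the singularity at $t=0$ and work with $t>0$.

Let $\Sigma$ be the set of nonzero $q\in\dot H^1$ with $\Delta q+f(q)=0$. Besides the ground state $W=(1+|x|^2/15)^{-3/2}$, it contains sign-changing, or \emph{excited}, states \cite{Ding,dPMPP}. The M\"obius maps $\varphi$ of $\R^5\cup\{\infty\}$ act on $\Sigma$ by $q\mapsto|\det D\varphi|^{3/10}q\circ\varphi$. We denote by $\M$ the orbit of a given $q\in\Sigma$ under the identity component of this group. We also set
\[
S_\lambda\phi=\lambda^{-\frac32}\phi(\cdot/\lambda),\qquad L_Q=-\Delta-f'(Q).
\]

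For $Q\in\Sigma$ and $|\ell|<1$, let $\vec Q_\ell\in\HH$ be the initial data of the Lorentz transform of $Q$ with speed $\ell$. The soliton resolution conjecture of Duyckaerts, Kenig and Merle \cite[Conjecture 5.5]{DKMs} predicts the following for a type II blow-up solution. There are a free wave $v_L$ and finitely many pairs $(Q^j,\ell_j)$, \emph{depending only on $u$}, such that along every sequence $t_n\to0$,
\begin{equation}\label{conj}
\vec u(t_n)=\vec v_L(t_n)+\sum_{j}\mathcal T_{j,n}\vec Q^j_{\ell_j}+o_{\HH}(1).
\end{equation}
Here $\mathcal T_{j,n}$ is the isometry of $\HH$ given by a dilation $\lambda_{j,n}$ and a translation $x_{j,n}$, and
\[
\frac{\lambda_{j,n}}{\lambda_{j',n}}+\frac{\lambda_{j',n}}{\lambda_{j,n}}+\frac{|x_{j,n}-x_{j',n}|}{\lambda_{j,n}}\to\infty\qquad\text{for }j\ne j'.
\]

\begin{definition}\label{def:states}
Let $q\in\Sigma$.
\begin{enumerate}
\item $q$ is \emph{non-degenerate} \cite{DKMc} if the kernel of $L_q$ in $\dot H^1$ equals $T_q\M$.
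\item $q$ is \emph{decaying} \cite{Y} if $|q(x)|\lesssim\la x\ra^{-4}$.
\item $q$ is \emph{axial} if it is even in each of $x_2,\dots,x_5$, and the function $x_1\mapsto q(x_1,0,0,0,0)$ has two consecutive zeros, both simple.
\item Two states are \emph{similar} if they differ by a translation, a dilation, an orthogonal map and a sign.
\end{enumerate}
\end{definition}

Non-degenerate axial states exist, see Lemma~\ref{le:crown}. Our main result is the following.

\begin{theorem}[A bubble without limiting shape]\label{main}
Let $q$ be a non-degenerate axial state and let $\beta>5$. There exist $T,\kappa>0$, a radial function $w_1\in H^2$, a continuous $1$-periodic curve $\bar P:\R\to\M$ and a solution $u$ of \eqref{wave} on $(0,T]$ such that
\begin{equation}\label{mainest}
\big\|\vec u(t)-\big(S_{t^\beta}\bar P(\log t),\,w_1\big)\big\|_{\HH}\lesssim t^{\kappa}\qquad\text{for }0<t\le T.
\end{equation}
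The curve $\bar P$ contains a continuum of pairwise non-similar states. Some of them are decaying and some are not.
\end{theorem}

\begin{corollary}\label{cor}
The solution $u$ is a type II blow-up solution for which \eqref{conj} is false. This remains so if orthogonal maps and signs are included in the $\mathcal T_{j,n}$.
\end{corollary}

\begin{remark}
Theorem~\ref{main} follows from Theorem~\ref{shadow}, which holds for every non-degenerate state, without symmetry. That theorem turns each discretely self-similar trajectory of a finite dimensional system on $\M$ into a blow-up solution. It also yields one-bubble blow-up with a \emph{fixed} excited profile, see Remark~\ref{rem:fixed}.
\end{remark}

\begin{remark}
The regular part $(0,w_1)$ has limited smoothness at the origin. We do not know whether the same behavior occurs with a smooth regular part, or in dimensions $3$ and $4$.
\end{remark}

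Soliton resolution is known for radial solutions \cite{DKMr,JL}. Without symmetry, a decomposition as in \eqref{conj} holds along \emph{one} sequence of times \cite{DJKM}. Type II blow-up with profile $W$ was constructed by Krieger, Schlag and Tataru \cite{KST} in dimension $3$, by Hillairet and Rapha\"el \cite{HR} in dimension $4$ and by Jendrej \cite{J} in dimension $5$; see also \cite{Sam}. Engelstein and Mendelson \cite{EM} obtained non-unique bubbles for wave maps into a specially designed target.

The closest earlier results are those of Chen, Holmer and Shen. They disproved the fixed-profile conjecture for \emph{global} solutions, in dimension $3$ \cite{CHS3,CHSt} and in dimension $5$ \cite{CHS5}, by using radiation to move an excited state along its conformal orbit. They also proposed a version of the conjecture in which only conformal classes are fixed \cite{CHS5,CHSc}, and Theorem~\ref{main} is consistent with it. The article \cite{CHSt} contains a 3D type II blow-up with two concentric bubbles, built from a sign-changing state. To our knowledge, the uniqueness of profiles at a finite time singularity was open in every dimension. The new difficulty is that infinitely many changes of shape must fit into a finite time. Each of them has to be accompanied by a contraction of the bubble, while the kinetic energy tends to zero.

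Our starting point is Yuan's construction of excited multi-solitons \cite{Y}. There, the solution is modulated along the whole conformal kernel. This creates a source term $G$ which is too large for the energy estimate, but which is orthogonal to the kernel and can therefore be removed by subtracting $\int\e G$ from the energy. We use this idea for motions of size one along $\M$. In \cite{Y} the orthogonality comes from a cubic cancellation. Here it holds because the profile solves a forced geodesic equation on $\M$, in the spirit of \cite{Man}. As in \cite{J}, the force is given by the value of the regular part at the origin.

Two more ingredients are needed. First, we steer both the scale and the shape with this single scalar force. The mechanism is related to the effective force of a vibrating field \cite[\S30]{LL}. Second, the change of shape produces terms of critical size $t^{-1}\|\vec\e\|_\HH^2$ in the energy estimate. We show that they are small on average by the RAGE theorem \cite{RS}. A comparable use of qualitative spectral information appears in adiabatic theory without a gap \cite{AE}.

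Section~\ref{S2} contains the geometry of $\M$ and the spectral theory. In Section~\ref{S3} we construct the motion of the profile and reduce our results to Theorem~\ref{shadow}. Section~\ref{S4} sets up the decomposition, and Section~\ref{S5} proves Theorem~\ref{shadow}.

\subsection{Notation}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the product of $L^2(\R^5)$, and $\la\phi,\psi\ra_{\dot H^1}=\la\nabla\phi,\nabla\psi\ra$. We set $F(u)=\frac3{10}|u|^{10/3}$ and
\[
\omega_\lambda=\lambda^{-\frac32}\la x/\lambda\ra^{-3},\qquad\text{so that}\qquad\|\omega_\lambda\|\simeq\lambda,\quad\|\omega_\lambda\|_{L^{10/3}}\simeq1.
\]
The smooth radial function $\chi$ equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$, and $\chi_t=\chi(\cdot/t)$. The embedding $\dot H^1\subset L^{10/3}$ and its dual are used without comment.

\section{Spectral theory along a conformal orbit}\label{S2}
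Throughout, $q$ is non-degenerate. By conformal invariance, so is every $Q\in\M$.

\subsection{Geometry of the orbit}
Let $\pi:\R^5\to\Sp^5\setminus\{\mathbf n\}$ be the inverse stereographic projection. To a function $\phi$ we associate $\tilde\phi$ by $\phi=(2/(1+|x|^2))^{3/2}\tilde\phi\circ\pi$. The $C^0$ norm of $\tilde\phi$ is equivalent to $\sup\la x\ra^3|\phi|$, and its $C^1$ norm controls $\|\phi\|_{H^1}$. By \cite[Proposition 3.1]{DKMc}, $q$ and its Kelvin transform are of class $C^4$, so $\tilde q\in C^4(\Sp^5)$.

We give $\M$ its smooth structure of homogeneous space. Then $Q\mapsto\tilde Q$ is an immersion of class $C^{4-j}$ into $C^j(\Sp^5)$ for $j=0,1$. In particular, $T_Q\M=\ker L_Q\subset L^2$, and the $L^2$ product is a Riemannian metric of class $C^3$ on $\M$.

Let $\Pi_Q$ be the $L^2$-orthogonal projection onto $T_Q\M$, and $\Pi_Q^\perp=1-\Pi_Q$. For a tangent field $V(t)$ along a curve $Q(t)$, we write
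\[
\dot V=D_tV+\II(\dot Q,V),\qquad D_tV=\Pi_Q\dot V.
\]
Thus $\II$ is the second fundamental form; in coordinates, $\II(\partial_jQ,\partial_kQ)=\Pi_Q^\perp\partial_j\partial_kQ$. We also define $\Pi^1_Q:L^2\to T_Q\M$ by
\[
\la\Pi_Q^1\eta,\Psi\ra_{\dot H^1}=-\la\eta,\Delta\Psi\ra\qquad\text{for all }\Psi\in T_Q\M.
\]
Let $\mathsf K\subset\M$ be compact, $Q\in S_\lambda\mathsf K$ and $\Psi,\Psi'\in T_Q\M$. By compactness and scaling,
\begin{equation}\label{geom}
\begin{gathered}
|Q|\lesssim\omega_\lambda,\qquad|\Psi|\lesssim\lambda^{-1}\|\Psi\|\omega_\lambda,\qquad\|\Psi\|_{\dot H^1}\simeq\lambda^{-1}\|\Psi\|,\\
\|\II(\Psi,\Psi')\|\lesssim\lambda^{-1}\|\Psi\|\|\Psi'\|,\qquad\|\Pi^1_Q\eta\|\lesssim\|\eta\|.
\end{gathered}
\end{equation}
Likewise, if $Q(t)$ is a curve through $Q$ and $\Psi(t)=\Pi_{Q(t)}\Psi$, then at the point $Q$,
\begin{equation}\label{frame}
\|\dot\Psi\|+\lambda\|\dot\Psi\|_{\dot H^1}\lesssim\lambda^{-1}\|\dot Q\|\|\Psi\|.
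\end{equation}

Finally, set
\begin{equation}\label{defA}
\A(Q)=\int f(Q)\,\dd x=3|\Sp^4|\lim_{|x|\to\infty}|x|^3Q(x).
\end{equation}
This is a positive multiple of $\tilde Q(\mathbf n)$. Hence $\A\in C^4(\M)$, and $Q$ is decaying if and only if $\A(Q)=0$. The function $\A$ is invariant under translations, and $\A(S_\lambda Q)=\lambda^{3/2}\A(Q)$. Its gradient on $\M$ is $\nabla\A(Q)=\Pi_Qf'(Q)$.

\subsection{Coercivity}
For $P\in\M$, the quadratic form of $L_P$ on $\dot H^1$ is a compact perturbation of $\|\cdot\|^2_{\dot H^1}$, and it is conformally invariant. So the number $J\ge1$ of negative eigenvalues of $L_P$ on $L^2$ is finite and independent of $P$. Let $Y_1,\dots,Y_J$ be an orthonormal basis of the negative spectral subspace; these functions decay exponentially. Set
\[
\mathcal V_P=\{\e\in\dot H^1:\ \la\e,Y_j\ra=0\text{ for all }j,\ \ \la\e,\Psi\ra_{\dot H^1}=0\text{ for all }\Psi\in T_P\M\}.
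\]
The next lemma is a form of \cite[Proposition 3.6]{DKMc} and of \cite[Proposition 2.3]{Y}.

\begin{lemma}\label{le:coer}
Let $(\Psi_k)$ be an $\dot H^1$-orthonormal basis of $T_P\M$. There is $c>0$, uniform for $P$ in compact sets, such that for all $\e\in\dot H^1$,
\[
\la L_P\e,\e\ra\ge c\|\e\|_{\dot H^1}^2-c^{-1}\Big(\sum_j\la\e,Y_j\ra^2+\sum_k\la\e,\Psi_k\ra_{\dot H^1}^2\Big).
\]
\end{lemma}
\begin{proof}
The form is nonnegative on $\{Y_j\}^\perp$. If it vanishes at some $\e\in\{Y_j\}^\perp$, then $L_P\e\in\operatorname{Span}(Y_j)$, and pairing with the $Y_j$ gives $L_P\e=0$. So the form is positive definite on $\mathcal V_P$. Being a compact perturbation of the norm, it is coercive there. The inequality follows, since the $Y_j$ and the $\Psi_k$ span a complement of $\mathcal V_P$. It is stable under small changes of $P$, which gives the uniformity.
\end{proof}

\subsection{Averaged local decay}
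Let $E_P\subset L^2$ be the orthogonal complement of $T_P\M$ and of the $Y_j$.

\begin{lemma}\label{le:rage}
For each $P\in\M$ there is a function $\varrho_P$, with $\varrho_P(\tau_0)\to0$ as $\tau_0\to\infty$, having the following property. Let $(\e,\eta):[0,\tau_0]\to\mathcal V_P\times E_P$ be weakly continuous, with $\|(\e,\eta)\|_\HH\le1$ and
\begin{equation}\label{lin}
\partial_\tau\e=\eta-\Pi^1_P\eta,\qquad\partial_\tau\eta=-L_P\e.
\end{equation}
Then
\[
\frac1{\tau_0}\int_0^{\tau_0}\Big(\|\la x\ra^{-2}\e\|^2+\|\Pi^1_P\eta\|^2\Big)\dd\tau\le\varrho_P(\tau_0).
\]
\end{lemma}
\begin{proof}
A bounded potential which is $o(|x|^{-1})$ produces no positive eigenvalue \cite{Kato}. So $B=(L_P|_{E_P})^{1/2}$ has purely continuous spectrum.

Equip $\mathcal V_P$ with the equivalent norm $\la L_P\e,\e\ra^{1/2}$. The map $\e\mapsto B\Pi_P^\perp\e$ is isometric from the dense subspace $\mathcal V_P\cap H^1$ into $E_P$. It extends to an isometry $\mathcal J:\mathcal V_P\to E_P$.

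Let $g\in E_P$ have compact spectral support in $(0,\infty)$. By density, $\la\mathcal J\e,g\ra=\la L_P\e,B^{-1}g\ra$. Hence \eqref{lin} gives
\[
\partial_\tau\la\mathcal J\e,g\ra=\la\eta,Bg\ra,\qquad\partial_\tau\la\eta,g\ra=-\la\mathcal J\e,Bg\ra.
\]
Therefore $z=\mathcal J\e+i\eta$ satisfies $z(\tau)=e^{-i\tau B}z(0)$, with $\|z(0)\|\lesssim1$.

We have $\e=\mathcal J^*\operatorname{Re}z$ and $\eta=\operatorname{Im}z$. The operators $\la x\ra^{-2}\mathcal J^*$ and $\Pi_P^1$ are real and compact from $E_P$ to $L^2$. It remains to use the uniform RAGE theorem: for $C$ compact,
\[
\Big\|\frac1{\tau_0}\int_0^{\tau_0}e^{i\tau B}C^*Ce^{-i\tau B}\dd\tau\Big\|_{L^2\to L^2}\to0.
\]
To see this, reduce by approximation to $C^*C=\la\cdot,g\ra g$. The squared Hilbert--Schmidt norm is then $\tau_0^{-2}\iint|\la e^{i(\tau-\tau')B}g,g\ra|^2\dd\tau\dd\tau'$, which tends to zero by Wiener's theorem.
\end{proof}

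\section{Self-similar motions of the profile}\label{S3}
\subsection{The reduced equation}
For a scalar function $v(t)$, the Lagrangian $\frac12\|\dot Q\|^2+v(t)\A(Q)$ on $\M$ has the Euler--Lagrange equation
\begin{equation}\label{red}
D_t\dot Q=v(t)\nabla\A(Q).
\end{equation}
Equivalently, $\ddot Q-vf'(Q)$ is orthogonal to $T_Q\M$. If $(Q,v)$ is a solution, then so is
\begin{equation}\label{sym}
\big(S_\mu Q(c_1t+c_2),\ \mu^{\frac12}c_1^2\,v(c_1t+c_2)\big),\qquad\mu>0,\ c_1\ne0,\ c_2\in\R.
\end{equation}

\begin{definition}
A \emph{self-similar trajectory of rate $\beta$} is a solution $(\bar Q,v)$ of \eqref{red} on $(0,\infty)$, with $\bar Q\in C^2$ and $v\in C^1$, such that
\[
\bar Q(et)=S_{e^\beta}\bar Q(t),\qquad v(et)=e^{\frac\beta2-2}v(t).
\]
Then $\bar Q(t)=S_{t^\beta}\bar P(\log t)$, where $\bar P$ is $1$-periodic.
\end{definition}

\begin{theorem}[Realization of trajectories]\label{shadow}
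Let $q$ be non-degenerate, and let $(\bar Q,v)$ be a self-similar trajectory of rate $\beta>5$. There exist $T,\kappa>0$, a radial $w_1\in H^2$ and a solution $u$ of \eqref{wave} on $(0,T]$ such that $\|\vec u(t)-(\bar Q(t),w_1)\|_\HH\lesssim t^\kappa$.
\end{theorem}

The proof is given in Sections~\ref{S4} and~\ref{S5}.

\subsection{A trajectory with oscillating shape}
\begin{proposition}\label{traj}
Let $q$ be axial and $\beta>0$. There is a self-similar trajectory of rate $\beta$ along which $\A$ takes both the value zero and nonzero values.
\end{proposition}
\begin{proof}
\textbf{Step 1.} Reduction by symmetry. Define $q_\theta$ by $\tilde q_\theta=\tilde q\circ k_\theta$, where $k_\theta$ is the rotation of $\Sp^5$ by the angle $\theta$ in the plane of the great circle $\pi(\R\mathbf e_1)\cup\{\mathbf n\}$. Set
\[
\Phi(c,\sigma,\theta)=(S_{e^\sigma}q_\theta)(\cdot-c\,\mathbf e_1),\qquad\text{so that}\qquad\A(\Phi)=e^{\frac32\sigma}\phi(\theta).
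\]
Here $\phi(\theta)$ is a positive multiple of $\tilde q(k_\theta\mathbf n)$. As $q$ is axial, $\phi$ has two consecutive simple zeros $\theta_-<\theta_+$. Changing $(Q,v)$ into $(-Q,-v)$ if needed, we assume that $\phi>0$ between them.

Let $H$ be the group of sign changes of $x_2,\dots,x_5$. The $H$-invariant conformal vector fields form a Lie algebra $\mathfrak g_1$ of dimension $3$. It is spanned by the generators of the translations along $\mathbf e_1$, of the dilations and of $k_\theta$. So the three partial derivatives of $\Phi$ span $\mathfrak g_1\Phi$. By averaging over $H$, this is the space of $H$-invariant elements of $T_\Phi\M$.

These three derivatives are independent. Indeed, a field in $\mathfrak g_1$ is determined by its restriction $p(x_1)\partial_{x_1}$ to the axis, where $p$ is a polynomial. If it annihilates $q$, then $pq'+\frac32p'q=0$ on the axis. So $p^3q^2$ is constant there. Since $q$ has a simple zero, $p=0$. The same conclusion holds at each $\Phi$ by conjugation.

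Along a curve in the range of $\Phi$, the function $\ddot Q-vf'(Q)$ is $H$-invariant. It is therefore orthogonal to $T_Q\M$ as soon as it is orthogonal to the derivatives of $\Phi$. So it suffices to solve the Euler--Lagrange equations in the variables $(c,\sigma,\theta)$.

Put $z=(\sigma,\theta)$. Completing the square, the Lagrangian reads
\[
\tfrac12\|\partial_{x_1}q_\theta\|^2\big(\dot c+\vartheta(\dot z)\big)^2+\tfrac12g(\dot z,\dot z)+v\A(z).
\]
Here $\vartheta$ is a one-form and $g$ is a $C^3$ metric on $\R^2$. Their coefficients are functions of $\theta$ multiplied by $e^\sigma$ and by $e^{2\sigma}$, respectively. If $\dot c=-\vartheta(\dot z)$, the first term does not contribute to the equations. We are left with
\begin{equation}\label{red2}
D_t\dot z=v\nabla\A(z)\qquad\text{on }(\R^2,g),
\end{equation}
which has the symmetries \eqref{sym}. The equation for $\sigma$ is
\begin{equation}\label{vir}
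\frac{\dd}{\dd t}g(\dot z,\partial_\sigma)=|\dot z|^2+\frac32v\A.
\end{equation}

\textbf{Step 2.} Leaving a decaying state. Let $z_0=(0,\theta_-)$ and $X_0=\nabla\A(z_0)\ne0$. Fix a smooth function $h$ with $h=0$ on $(-\infty,\frac14]$ and $h=1$ on $[\frac34,\infty)$. For small $\epsilon>0$, solve \eqref{red2} with $z(0)=z_0$, $\dot z(0)=0$ and
\begin{equation}\label{feed}
v=\frac{\epsilon\ddot h-\nabla^2\A(\dot z,\dot z)}{|\nabla\A|^2}.
\end{equation}
Then $v\in C^1$ and $\A(z(t))=\epsilon h(t)$. For $t\le\frac14$ we have $z=z_0$ and $v=0$. The solution is a $C^2$ function of $\epsilon$, so on $[0,1]$,
\[
z=z_0+O(\epsilon),\qquad\dot z=\epsilon\dot h\frac{X_0}{|X_0|^2}+O(\epsilon^2),\qquad v=\frac{\epsilon\ddot h}{|X_0|^2}+O(\epsilon^2).
\]
Integrating \eqref{vir}, we find
\[
g(\dot z,\partial_\sigma)\big|_{t=1}=\frac{\epsilon^2}{|X_0|^2}\int_0^1\Big(\dot h^2+\frac32h\ddot h\Big)\dd t+O(\epsilon^3)
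=-\frac{\epsilon^2}{2|X_0|^2}\int_0^1\dot h^2\,\dd t+O(\epsilon^3)<0.
\]
At $t=1$ we also have $\frac32\phi\dot\sigma+\phi'\dot\theta=0$, where $0<\phi=O(\epsilon)$ and $\phi'$ is close to $\phi'(\theta_-)>0$. Thus $\dot\theta=O(\epsilon)\dot\sigma$. It follows that $\dot\sigma(1)<0$, and then that $\dot\theta(1)>0$.

For $t\ge1$, the point $z(t)$ stays on the level curve
\[
\Gamma_\epsilon=\{\sigma=\tfrac23\log(\epsilon/\phi(\theta)),\ \theta_-<\theta<\theta_+\},
\]
on which $\nabla\A\ne0$. Its speed is constant, because $\frac{\dd}{\dd t}|\dot z|^2=2v\frac{\dd}{\dd t}\A=0$. So $\theta$ increases, and it reaches $\theta_*=\frac12(\theta_-+\theta_+)$ in finite time.

In the same way, for small $\epsilon'>0$ there is a solution which starts from rest at $(0,\theta_+)$ and reaches $\theta_*$ along $\Gamma_{\epsilon'}$ with $\theta$ decreasing.

\textbf{Step 3.} Motions from rest to rest. Apply \eqref{sym} to the second solution with $\mu=(\epsilon/\epsilon')^{2/3}$, which maps $\Gamma_{\epsilon'}$ to $\Gamma_\epsilon$. Choose $c_1<0$ and $c_2$ so that it passes through $\theta_*$ at the same time and with the same velocity as the first solution. Near this time, both solve the autonomous system \eqref{red2}, \eqref{feed} with $\ddot h=0$, so they coincide.

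Gluing them gives a solution, with $v\in C^1$, which goes from rest at $(0,\theta_-)$ to rest at $(\frac23\log(\epsilon/\epsilon'),\theta_+)$. The number $\log(\epsilon/\epsilon')$ is arbitrary. We concatenate such a motion with the reverse of another one, suitably dilated, and we rescale time. This gives a solution on $[1,e]$ which goes from $(0,\theta_-)$ to $(\beta,\theta_-)$, and for which $z$ is constant and $v=0$ near both endpoints.

By \eqref{sym}, the rules $z(et)=z(t)+(\beta,0)$ and $v(et)=e^{\beta/2-2}v(t)$ extend it to a solution on $(0,\infty)$. Since $|\vartheta(\dot z)|\lesssim t^{\beta-1}$, we may set $c(t)=-\int_0^t\vartheta(\dot z)$, and then $c(et)=e^\beta c(t)$. The curve $\bar Q=\Phi(c,\sigma,\theta)$ has the required properties.
\end{proof}

\subsection{Existence of axial states}
We use the states of del Pino, Musso, Pacard and Pistoia \cite{dPMPP}, see also \cite[Section 2]{MW}. Let $U_*=(2/(1+|x|^2))^{3/2}$. For every large $k$ there is a function $u_k$, a fixed multiple of which belongs to $\Sigma$, with the following properties. It is even in $x_2,\dots,x_5$, it is invariant under the rotation by $2\pi/k$ in the $(x_1,x_2)$-plane, and
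\begin{equation}\label{crown}
\Big|u_k-U_*+\sum_{j=0}^{k-1}U_j\Big|\le o(1)\Big(U_*+\sum_{j=0}^{k-1}U_j\Big)\quad\text{uniformly as }k\to\infty.
\end{equation}
Here $U_j=(S_{\mu_k}U_*)(\cdot-\xi_j)$, $\xi_j=\sqrt{1-\mu_k^2}\,(e^{2\pi ij/k},0)\in\mathbb C\times\R^3$, and $k^2\mu_k$ has a positive limit. Musso and Wei \cite[Theorem 1.1]{MW} proved that these states are non-degenerate along a sequence $k\to\infty$.

\begin{lemma}\label{le:crown}
For all large $k$, the state given by $u_k$ is axial.
\end{lemma}
\begin{proof}
By \eqref{crown}, there is $c_0>0$ such that
\[
u_k(\mathbf e_1+y/k)\to\psi(y)=1-c_0\sum_{j\in\mathbb Z}|y-2\pi j\mathbf e_2|^{-3},
\]
locally uniformly outside $2\pi\mathbb Z\mathbf e_2$. The Laplacian in $y$ of the left-hand side is locally $O(k^{-2})$ there, so the convergence holds in $C^1_{\rm loc}$. The function $r\mapsto\psi(r\mathbf e_1)$ is even. On $(0,\infty)$ it has positive derivative and goes from $-\infty$ to $1$. So it has exactly two zeros, and they are simple. Moreover, for $r_1$ small and $k$ large, \eqref{crown} gives $u_k<0$ on $|x-\mathbf e_1|\le r_1/k$, because $U_0\gtrsim r_1^{-3}$ there. The claim follows.
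\end{proof}

\begin{remark}\label{rem:fixed}
Let $q$ be one of these non-degenerate states, with $k$ large. The elements of $T_q\M$ having the symmetries of $q$ are the multiples of $\Lambda q=\frac32q+x\cdot\nabla q$. Moreover $\la f'(q),\Lambda q\ra=-\frac32\A(q)$, which is nonzero by \eqref{crown}. Hence $S_{t^\beta}q$ solves \eqref{red} with $v$ a multiple of $t^{\beta/2-2}$. For each $\beta>5$, Theorem~\ref{shadow} gives a blow-up solution with the fixed sign-changing profile $q$.
\end{remark}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor} from Theorem~\ref{shadow}}
Apply Theorem~\ref{shadow} to the trajectory of Proposition~\ref{traj}. This gives \eqref{mainest}. The quantity $|\A(Q)|\,\|Q\|_{L^\infty}$ is continuous on $\M$ and takes equal values on similar states. Along $\bar P$ it takes the value zero and also positive values, so its range is a nontrivial interval. This proves Theorem~\ref{main}.

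By \eqref{mainest}, $\vec u(t)$ is bounded. It converges weakly, but not strongly, as $t\to0$. So $u$ is a type II blow-up solution.

Assume \eqref{conj}. Fix $s\in\R$, take $t_n=e^{s-n}$, and dilate both sides by the factor $t_n^{-\beta}$. The left-hand side converges weakly to $(\bar P(s),0)$, and the free wave converges weakly to zero. After extraction, each term of the sum either converges weakly to zero or has convergent parameters. By the orthogonality of the parameters, at most one term is of the second kind. Since $\bar P(s)\ne0$, the pair $(\bar P(s),0)$ is a transform of some $\vec Q^j_{\ell_j}$. Its second component vanishes, so $\ell_j=0$ and $\bar P(s)$ is similar to $Q^j$. Thus $\bar P$ meets only finitely many similarity classes, which is a contradiction. \qed

\section{Decomposition around the moving profile}\label{S4}
From now on, $(\bar Q,v)$ is a self-similar trajectory of rate $\beta>5$. We write
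\[
s=\log t,\qquad\lambda=t^\beta,\qquad b=\frac\lambda t,\qquad\gamma=\frac\beta2-2>\frac12,\qquad\omega=\omega_\lambda.
\]
All times lie in $(0,T]$, where $T$ is small. Implicit constants depend only on $(\bar Q,v)$ and on the choices made in \S\ref{SS:coord}. Note that
\begin{equation}\label{basic}
|v|+t|\dot v|\lesssim t^\gamma=\lambda^{\frac12}t^{-2},\qquad b^{\frac12}\le t^2,\qquad b^{\frac32}\le\lambda t.
\end{equation}

\subsection{The regular part}
Define
\[
w_1(x)=3\chi(x)|x|^{-3}\int_0^{|x|}\tau v(\tau)\,\dd\tau.
\]
Then $|\nabla^jw_1|\lesssim|x|^{\gamma-1-j}$ for $j\le2$. Since $\gamma>\frac12$, we have $w_1\in H^2$. Let $w$ be the solution of \eqref{wave} with $\vec w(0)=(0,w_1)$.

\begin{lemma}\label{le:w}
The solution $\vec w$ is bounded in $H^3\times H^2$ on $[0,T]$ and is supported in $|x|\le3$. Moreover $\|\vec w(t)-(0,w_1)\|_\HH\lesssim t$, and
\begin{equation}\label{wv}
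|w(t,x)-v(t)|\lesssim t^\gamma\big((|x|/t)^{\frac12}+b^{\frac23}\big)\qquad\text{for }|x|\le t.
\end{equation}
\end{lemma}
\begin{proof}
In dimension $5$, $H^3\subset C^{0,1/2}\cap W^{1,4}$. Hence $\|f(\psi)\|_{H^2}\lesssim\|\psi\|_{H^3}^{7/3}$. The first assertions follow from the energy inequality, the equation and finite speed of propagation.

Fix $t$. Let $\psi$ be the solution of \eqref{wave}, and $\psi_L$ the free wave, with data $(0,\chi(y/2)t^{5/2}w_1(ty))$. The $H^3\times H^2$ norm of the data is $O(t^{\gamma+3/2})=O(b^{1/2})$. Therefore
\[
\|\psi_L(1)\|_{H^3}\lesssim b^{\frac12},\qquad\|\psi(1)-\psi_L(1)\|_{H^3}\lesssim b^{\frac76}.
\]
By finite speed of propagation, $\psi(1,y)=t^{3/2}w(t,ty)$ for $|y|\le1$. The free wave with radial data $(0,g)$ takes the value $\frac1{3\tau}\partial_\tau(\tau^3g(\tau))$ at the point $(\tau,0)$. So $\psi_L(1,0)=t^{3/2}v(t)$, and \eqref{wv} follows from $H^3\subset C^{0,1/2}$.
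\end{proof}

\subsection{Coordinates near the trajectory}\label{SS:coord}
For a curve $(Q,V)$ in $T\M$, set
\begin{equation}\label{defm}
\m_1=\dot Q-V,\qquad\m_2=D_tV-v\nabla\A(Q),\qquad Z=(S_\lambda^{-1}Q,\,tS_\lambda^{-1}V)\in T\M.
\end{equation}
By \eqref{sym}, the system $\m_1=\m_2=0$ becomes a differential equation for $Z(s)$. Its vector field is $C^1$ and $1$-periodic in $s$, and $(\bar Q,\dot{\bar Q})$ corresponds to a periodic solution $\bar Z(s)$. For a general curve with $Z$ in a compact set, the equation holds with an error $O(b^{-1}\|\m_1\|+tb^{-1}\|\m_2\|)$.

Using a frame along $\bar Z$ of period $2$ and the exponential map of any smooth metric on $T\M$, we introduce periodic coordinates $\zeta\in\R^{2\dim\M}$ centered at $\bar Z(s)$. By Floquet's theorem, after a real periodic linear change of coordinates,
\begin{equation}\label{floq}
\frac{\dd\zeta}{\dd s}=\mathsf B\zeta+o(|\zeta|)+O\big(b^{-1}\|\m_1\|+tb^{-1}\|\m_2\|\big),
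\end{equation}
where $\mathsf B$ is a constant matrix and $o(|\zeta|)$ is uniform in $s$.

Fix $\kappa\in(0,1)$ which is not the real part of an eigenvalue of $\mathsf B$. Split $\zeta=\zeta^++\zeta^-\in E^+\oplus E^-$ according to whether the real parts are above or below $\kappa$. For a suitable Euclidean product and some $c_*>0$,
\begin{equation}\label{gap}
\pm(\mathsf B-\kappa)\zeta^\pm\cdot\zeta^\pm\ge c_*|\zeta^\pm|^2.
\end{equation}

Next, the map $s\mapsto f'(\bar P(s))$ is $C^1$ and periodic with values in $L^\infty\cap L^5$. The $J$ negative eigenvalues of $L_{\bar P(s)}$ stay in a compact subset of $(-\infty,0)$, so the corresponding Riesz projection is $C^1$. Choose an orthonormal basis $Y(s)=(Y_1,\dots,Y_J)$ of its range, $C^1$ and of period $2$. Then
\[
L_{\bar P(s)}Y=-M(s)^2Y,
\]
where the matrix $M(s)$ is $C^1$, periodic, symmetric and positive definite. The functions $Y$ and $\nabla Y$ decay exponentially, uniformly in $s$. Differentiating $(-\Delta+M^2)Y=f'(\bar P)Y$ shows that $\partial_sY$ is bounded in $L^2\cap L^{10/7}$. Thus $Y_\lambda=\lambda^{-5/2}Y(s,\cdot/\lambda)$ satisfies
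\begin{equation}\label{Yb}
\lambda\|Y_\lambda\|_{L^{10/3}}+\lambda^{-1}\|Y_\lambda\|_{L^{10/7}}+t\|\partial_tY_\lambda\|+t\lambda^{-1}\|\partial_tY_\lambda\|_{L^{10/7}}\lesssim1.
\end{equation}

\subsection{Modulation and bootstrap setting}
We consider solutions with data in $(\dot H^2\cap\dot H^1)\times H^1$. This regularity persists on the interval of existence \cite[Appendix B]{J}, which justifies the computations below. We write
\begin{equation}\label{dec}
u=Q+w+\e,\qquad\partial_tu=V+\partial_tw+\eta,\qquad(Q,V)\in T\M,
\end{equation}
and we require that
\begin{equation}\label{orth}
\la\e,\Psi\ra_{\dot H^1}=0,\qquad\la\eta,\Psi\ra=0\qquad\text{for all }\Psi\in T_Q\M.
\end{equation}
Suppose that such a decomposition holds at some time, with $\zeta$ and $\|\e\|_{\dot H^1}$ small. By the implicit function theorem, it extends uniquely to nearby times and nearby solutions, and $(Q,V)$ is $C^1$ in $t$. Set $\vec\e=(\e,\eta)$ and
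\[
a^\pm=\lambda^{-1}M\la\e,Y_\lambda\ra\pm\la\eta,Y_\lambda\ra\in\R^J.
\]
The bootstrap estimates are
\begin{equation}\label{boot}
\|\vec\e\|_\HH\le\lambda,\qquad|\zeta^\pm|\le t^\kappa,\qquad|a^+|\le\lambda t^{\frac\kappa2},\qquad|a^-|\le2\lambda t^{\frac\kappa2}.
\end{equation}
Under \eqref{boot}, the state $S_\lambda^{-1}Q$ lies in a fixed compact set, at distance $O(t^\kappa)$ from $\bar P(s)$. Moreover, with $U=Q+w$,
\begin{equation}\label{cons}
\begin{gathered}
\|V\|\lesssim b,\qquad|V|\lesssim t^{-1}\omega,\qquad\|\vec u-(\bar Q,w_1)\|_\HH\lesssim t^\kappa,\\
\|f'(U)-f'(\bar Q)\|_{L^{5/2}}\lesssim t^\kappa.
\end{gathered}
\end{equation}
We introduce
\begin{align*}
G&=v\,\Pi_Q^\perp f'(Q)-\II(V,V),\\
R&=f(U)-f(Q)-f(w)-vf'(Q),\\
\N&=f(U+\e)-f(U)-f'(U)\e.
\end{align*}
The essential property of $G$ is that
\begin{equation}\label{cancel}
\la G,\Psi\ra=0\qquad\text{for all }\Psi\in T_Q\M.
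\end{equation}

\begin{proposition}[Properties of the decomposition]\label{pr:dec}
Assume \eqref{boot} on an interval.
\begin{enumerate}
\item \emph{Equation of $\vec\e$.}
\begin{equation}\label{eqe}
\left\{\begin{aligned}
\partial_t\e&=\eta-\m_1,\\
\partial_t\eta&=\Delta\e+f(U+\e)-f(U)+G+R-\m_2-\II(\m_1,V).
\end{aligned}\right.
\end{equation}
\item \emph{Error terms.}
\begin{equation}\label{err}
\|R\|\lesssim\lambda,\qquad\|\N\|_{L^{10/7}}\lesssim\lambda^2,\qquad\|\omega(f'(U)-f'(Q))\|_{L^{10/7}}\lesssim\lambda^{\frac32}.
\end{equation}
\item \emph{Modulation terms.}
\begin{equation}\label{mod}
\|\m_1\|\lesssim\lambda,\qquad\|\m_1-\Pi_Q^1\eta\|\lesssim\lambda b,\qquad\|\m_2\|\lesssim b.
\end{equation}
\item \emph{Source term.}
\begin{equation}\label{estG}
\begin{gathered}
\|G\|\lesssim b/t,\qquad\|\chi_tG\|_{L^{10/7}}\lesssim\lambda t,\\
\|(1-\chi_t)G\|+\|\partial_t(\chi_tG)\|_{L^{10/7}}\lesssim\lambda.
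\end{gathered}
\end{equation}
\item \emph{Exponential directions.}
\begin{equation}\label{eqa}
|\dot a^\pm\mp\lambda^{-1}Ma^\pm|\lesssim t^\kappa.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Proof of (i). Insert \eqref{dec} in \eqref{wave}. Then use the equations of $Q$ and $w$, and
\[
\dot V=v\,\Pi_Qf'(Q)+\m_2+\II(V,V)+\II(\m_1,V).
\]

Proof of (ii). Separating the cases $|w|\le|Q|$ and $|w|>|Q|$, we get
\[
|R|\lesssim|Q||w|^{\frac43}+\omega^{\frac43}|w-v|.
\]
Since $w$ is bounded, the first term is $O(\lambda)$ in $L^2$. By \eqref{wv} and \eqref{basic}, the $L^2$ norm of the second term on $|x|\le t$ is $O(t^\gamma\lambda^{1/2}b^{1/2})=O(b^{3/2}/t)=O(\lambda)$. On $|x|\ge t$ it is $O(\lambda^2t^{-3/2})=O(\lambda)$. The bound on $\N$ follows from H\"older's inequality and
\begin{equation}\label{Npt}
|\N|\lesssim\big(\omega^{\frac13}+|w|^{\frac13}\big)\e^2+|\e|^{\frac73}.
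\end{equation}
Finally, $|f'(U)-f'(Q)|\lesssim\omega^{1/3}+\mathbf 1_{|x|\le3}$. Both $\omega^{4/3}$ and $\omega\mathbf 1_{|x|\le3}$ are $O(\lambda^{3/2})$ in $L^{10/7}$.

Proof of (iii). Fix a time and $\Psi\in T_Q\M$, and extend $\Psi$ as in \eqref{frame}. Differentiating the first relation in \eqref{orth} gives
\[
\la\m_1-\Pi_Q^1\eta,\Psi\ra_{\dot H^1}=\la\e,\dot\Psi\ra_{\dot H^1}.
\]
Take $\Psi=\m_1-\Pi^1_Q\eta$. By \eqref{geom} and \eqref{frame},
\[
\|\m_1-\Pi_Q^1\eta\|\lesssim\lambda\|\dot Q\|\lesssim\lambda(b+\|\m_1\|).
\]
This proves the first two bounds. It also gives $\|\dot Q\|\lesssim b$ and
\begin{equation}\label{IIm}
\|\II(\m_1,V)\|\lesssim t^{-1}\|\m_1\|\lesssim b.
\end{equation}
Now take $\|\Psi\|=1$ and differentiate the second relation in \eqref{orth}. Since $L_Q\Psi=0$, and since $G$ and $\II$ are orthogonal to $\Psi$,
\[
\la\m_2,\Psi\ra=\la(f'(U)-f'(Q))\e+\N+R,\Psi\ra+\la\eta,\dot\Psi\ra.
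\]
By \eqref{geom}, \eqref{frame} and \eqref{err}, the right-hand side is $O(\lambda^{3/2}+\lambda+\lambda/t)=O(b)$.

Proof of (iv). The map
\[
\Theta(\nu,P,\Xi)=\nu\,\Pi_P^\perp f'(P)-\II_P(\Xi,\Xi)
\]
is $C^1$ on $\R\times T\M$ for the norm $\sup\la x\ra^3|\cdot|$. For any constants $t_1,\lambda_1>0$,
\[
G=t_1^{-2}S_{\lambda_1}\Theta\big(t_1^2\lambda_1^{-\frac12}v,\ S_{\lambda_1}^{-1}Q,\ t_1S_{\lambda_1}^{-1}V\big).
\]
Take $\lambda_1=t_1^\beta$. At $t=t_1$, the arguments of $\Theta$ lie in a compact set. Their time derivatives are $O(1/t)$, by \eqref{basic} and because $\|\dot Q\|+t\|D_tV\|\lesssim b$. Thus
\[
|G|+t|\partial_tG|\lesssim t^{-2}\omega.
\]
Since $\omega\le\lambda^{3/2}|x|^{-3}$, we have
\[
t^{-2}\|\omega\|_{L^{10/7}(|x|\le2t)}\lesssim b^{\frac32},\qquad t^{-2}\|\omega\|_{L^2(|x|\ge t)}\lesssim b^{\frac32}/t.
\]
We conclude by \eqref{basic}.

Proof of (v). By \eqref{Yb}, the terms of $\dot a^\pm$ in which the derivative falls on $\lambda$, $M$ or $Y_\lambda$ are $O(b)$. In \eqref{eqe}, write
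\[
\Delta\e+f(U+\e)-f(U)=-L_{\bar Q}\e+(f'(U)-f'(\bar Q))\e+\N.
\]
Since $L_{\bar Q}Y_\lambda=-\lambda^{-2}M^2Y_\lambda$, the terms $\eta$ and $-L_{\bar Q}\e$ contribute exactly $\pm\lambda^{-1}Ma^\pm$.

The functions $Y_\lambda$ are orthogonal to $T_{\bar Q}\M$, and $\|\Pi_Q-\Pi_{\bar Q}\|_{L^2\to L^2}\lesssim t^\kappa$. So $\lambda^{-1}|\la\m_1,Y_\lambda\ra|\lesssim t^\kappa$. By \eqref{cons}, \eqref{err} and \eqref{Yb},
\[
|\la(f'(U)-f'(\bar Q))\e+\N,Y_\lambda\ra|\lesssim t^\kappa+\lambda.
\]
The remaining terms of \eqref{eqe} are $O(b/t)$ in $L^2$, and $b/t\le t^\kappa$.
\end{proof}

\section{Proof of Theorem~\ref{shadow}}\label{S5}
As in \cite{J,Y}, the solution is a weak limit of solutions which start closer and closer to the singular time.

\begin{proposition}[Uniform estimates]\label{pr:unif}
There is $T_1>0$ such that, whenever $0<t_0<T\le T_1$, some solution of \eqref{wave} is defined on $[t_0,T]$ and satisfies \eqref{dec}, \eqref{orth} and \eqref{boot} there.
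\end{proposition}

\subsection{Proof of Theorem~\ref{shadow} from Proposition~\ref{pr:unif}}
We use the weak continuity of the flow, see \cite[Appendix]{JM} and \cite[Proposition 4.2]{Y}. It provides $\epsilon_0>0$ with the following property. Let $\vec u_n$ be solutions on a compact interval which stay within distance $\epsilon_0$ of a compact subset of $\HH$, and which converge weakly at one endpoint. Then the solution issued from the limit exists on the whole interval, and it is the weak limit of $\vec u_n$ at each time.

Let $u_n$ be given by Proposition~\ref{pr:unif} with $t_0=T/n$. By \eqref{cons},
\[
\|\vec u_n(t)-(\bar Q(t),w_1)\|_\HH\le Ct^\kappa\qquad\text{on }[T/n,T],
\]
with $C$ independent of $n$ and $T$. Fix $T$ with $CT^\kappa\le\epsilon_0$, and extract a weak limit of $\vec u_n(T)$. The corresponding solution exists on $[t,T]$ for every $t>0$. It satisfies the same bound, by weak lower semicontinuity of the norm. \qed

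\subsection{Smallness of the local norm on average}
Set
\[
\D^2=\lambda^{-2}\Big(\int\omega^{\frac43}\e^2\,\dd x+\|\Pi_Q^1\eta\|^2\Big).
\]
Under \eqref{boot} we have $\D\lesssim1$. The next lemma improves this bound on intervals which are long compared to $\lambda$ and short compared to $t$.

\begin{lemma}\label{le:avg}
For each $\delta>0$ there is $T_\delta>0$ with the following property. If a solution satisfies \eqref{boot} on $I=[t,t+tb(t)^{1/2}]\subset(0,T_\delta]$, then $\int_I\D^2\le\delta^2|I|$.
\end{lemma}
\begin{proof}
Otherwise there are $t_n\to0$, intervals $I_n$ of this form starting at $t_n$, and solutions for which the mean of $\D^2$ on $I_n$ exceeds $\delta^2$. Let $\lambda_n=t_n^\beta$. After extraction, $\log t_n$ converges modulo $2$, so $\bar P(\log t_n)$ converges to some $P\in\M$. Since $|I_n|/t_n\to0$, we have $\lambda/\lambda_n\to1$ and $S_{\lambda_n}^{-1}Q\to P$, uniformly on $I_n$.

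Fix $\tau_0$ with $\varrho_P(\tau_0)<\delta^2/2$. Recall that $\D$ is bounded and that $|I_n|/\lambda_n\to\infty$. So for large $n$, the mean of $\D^2$ is at least $\delta^2/2$ on some interval $[t_n',t_n'+\tau_0\lambda_n]\subset I_n$. For $\tau\in[0,\tau_0]$, set
\[
\e_n(\tau,y)=\lambda_n^{\frac12}\e(t_n'+\lambda_n\tau,\lambda_ny),\qquad\eta_n(\tau,y)=\lambda_n^{\frac32}\eta(t_n'+\lambda_n\tau,\lambda_ny).
\]
Then $\|(\e_n,\eta_n)\|_\HH\le1+o(1)$. By Proposition~\ref{pr:dec}, \eqref{cons} and \eqref{IIm}, uniformly in $\tau$,
\[
\partial_\tau\e_n=\eta_n-\Pi_P^1\eta_n+o_{L^2}(1),\qquad\partial_\tau\eta_n=-L_P\e_n+o_{L^{10/7}}(1)+O_{L^2}\big(b(t_n)/t_n\big).
\]
By the Arzel\`a--Ascoli theorem, a subsequence converges weakly in $\HH$, for every $\tau$, to a weakly continuous solution $(\e_\infty,\eta_\infty)$ of \eqref{lin} of norm at most $1$. Passing to the limit in \eqref{orth} and in $|a^\pm|\le2\lambda t^{\kappa/2}$, we see that it takes values in $\mathcal V_P\times E_P$.

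The map $\e\mapsto\la y\ra^{-2}\e$ is compact from $\dot H^1$ to $L^2$, and $\Pi_P^1$ has finite rank. Hence
\[
\D(t_n'+\lambda_n\tau)^2\to\|\la y\ra^{-2}\e_\infty(\tau)\|^2+\|\Pi_P^1\eta_\infty(\tau)\|^2.
\]
By dominated convergence, the mean of the right-hand side on $[0,\tau_0]$ is at least $\delta^2/2$. This contradicts Lemma~\ref{le:rage}.
\end{proof}

\subsection{Energy functional}
Following \cite{Y}, we correct the energy by the source term. Set $\mathcal K=\mathcal E-\mathcal G$, where
\[
\mathcal E=\frac12\|\vec\e\|_\HH^2-\int\big(F(U+\e)-F(U)-f(U)\e\big)\dd x,\qquad\mathcal G=\la\e,\chi_tG\ra.
\]

\begin{proposition}\label{pr:en}
Under \eqref{boot}, the following hold.
\begin{enumerate}
\item \emph{Coercivity.} For some constants $c,C>0$,
\begin{equation}\label{Kcoer}
c\|\vec\e\|_\HH^2\le\mathcal K+Ct^\kappa\lambda^2.
\end{equation}
\item \emph{Time variation.}
\begin{equation}\label{Kvar}
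|\dot{\mathcal K}|\lesssim\frac{\lambda^2}t\big(\D+t^{\frac13}\big).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Proof of (i). By Taylor's formula, \eqref{cons} and \eqref{estG},
\[
\mathcal K=\tfrac12\|\eta\|^2+\tfrac12\la L_{\bar Q}\e,\e\ra+O(t^\kappa\lambda^2).
\]
We apply Lemma~\ref{le:coer} to $\bar P(s)$ and $S_\lambda^{-1}\e$. The projections on the $Y_j$ are $O(|a^+|+|a^-|)=O(\lambda t^{\kappa/2})$. The projections on $T_{\bar P(s)}\M$ are $O(\lambda t^\kappa)$, by \eqref{orth} and $|\zeta|\lesssim t^\kappa$. This gives \eqref{Kcoer}.

Proof of (ii). \textbf{Step 1.} Variation of $\mathcal E$. By \eqref{eqe},
\[
\dot{\mathcal E}=\la\eta,G+R-\m_2-\II(\m_1,V)\ra+\la\m_1,\Delta\e+f(U+\e)-f(U)\ra-\la\partial_tU,\N\ra.
\]
We have $\la\eta,\m_2\ra=0$, $L_Q\m_1=0$ and $\partial_tU=V+\m_1+\partial_tw$. Therefore
\[
\dot{\mathcal E}=\la\eta,G\ra+\la\eta,R-\II(\m_1,V)\ra+\la\m_1,(f'(U)-f'(Q))\e\ra-\la V+\partial_tw,\N\ra.
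\]
By \eqref{err}, \eqref{mod} and \eqref{IIm},
\[
|\la\eta,R-\II(\m_1,V)\ra|\lesssim\lambda^2+\frac\lambda t\|\m_1\|\lesssim\lambda^2+\frac{\lambda^2}t(\D+b).
\]
Since $|\m_1|\lesssim\omega$ and $\|\partial_tw\|_{L^{10/3}}\lesssim1$, the bounds \eqref{err} also give
\[
|\la\m_1,(f'(U)-f'(Q))\e\ra|\lesssim\lambda^{\frac52},\qquad|\la\partial_tw,\N\ra|\lesssim\lambda^2.
\]
Finally, by \eqref{Npt}, $|V|\lesssim\omega/t$ and $\|w\|_{L^{10/3}}\lesssim t$,
\[
|\la V,\N\ra|\lesssim\frac1t\Big(\int\omega^{\frac43}\e^2\,\dd x+t^{\frac13}\lambda^2+\lambda^{\frac73}\Big)\lesssim\frac{\lambda^2}t\big(\D+t^{\frac13}\big).
\]
Thus $\dot{\mathcal E}=\la\eta,G\ra+O\big(\lambda^2t^{-1}(\D+t^{1/3})\big)$.

\textbf{Step 2.} Variation of $\mathcal G$. By \eqref{cancel}, $\la\m_1,G\ra=0$. Hence
\begin{align*}
\dot{\mathcal G}&=\la\eta-\m_1,\chi_tG\ra+\la\e,\partial_t(\chi_tG)\ra\\
&=\la\eta,G\ra-\la\eta-\m_1,(1-\chi_t)G\ra+\la\e,\partial_t(\chi_tG)\ra=\la\eta,G\ra+O(\lambda^2),
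\end{align*}
where we used \eqref{mod} and \eqref{estG}. The term $\la\eta,G\ra$ cancels in $\dot{\mathcal K}$, and \eqref{Kvar} follows.
\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:unif}}
\textbf{Step 1.} Initial data. Let $\mathcal B$ be the product of the closed unit balls of $\R^J$ and $E^+$. For $(\mathbf a,\mathbf z)\in\mathcal B$, define data at $t=t_0$ through \eqref{dec} as follows. The pair $(Q,V)$ is given by $\zeta=t_0^\kappa\mathbf z$, and
\[
\e=0,\qquad\eta=\Pi_Q^\perp(\mathbf c\cdot Y_\lambda),
\]
where $\mathbf c\in\R^J$ is determined by $\la\eta,Y_\lambda\ra=\lambda t_0^{\kappa/2}\mathbf a$. The matrix of this linear system is the identity up to $O(t_0^\kappa)$. So the data depend continuously on $(\mathbf a,\mathbf z)$. They have the required regularity and satisfy \eqref{orth}. At $t=t_0$,
\begin{equation}\label{init}
a^\pm=\pm\lambda t_0^{\frac\kappa2}\mathbf a,\qquad\zeta^+=t_0^\kappa\mathbf z,\qquad\zeta^-=0,\qquad\|\vec\e\|_\HH\lesssim\lambda t_0^{\frac\kappa2}.
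\end{equation}

Let $T^*=T^*(\mathbf a,\mathbf z)$ be the supremum of the $t\in[t_0,T]$ such that the solution exists and satisfies \eqref{boot} on $[t_0,t]$. On $[t_0,T^*)$, by \eqref{cons}, $\vec u$ stays within $O(T^\kappa)$ of a compact subset of $\HH$. So the free evolution of $\vec u(t)$ has small Strichartz norm on an interval whose length is independent of $t$. By the local theory, the solution extends beyond $T^*$, and so does its decomposition.

\textbf{Step 2.} The energy norm. Let $\delta>0$, $T\le T_\delta$ and $t\in[t_0,T^*]$. Divide $[t_0,t]$ into consecutive intervals as in Lemma~\ref{le:avg}, followed by one shorter interval. On each of them, the function $t'\mapsto\lambda(t')^2/t'$ varies by a bounded factor. The lemma and the Cauchy--Schwarz inequality give
\[
\int_{t_0}^t\frac{\lambda(t')^2}{t'}\D(t')\,\dd t'\lesssim\big(\delta+b(t)^{\frac12}\big)\lambda(t)^2.
\]
By \eqref{init}, $\mathcal K(t_0)\lesssim t^\kappa\lambda(t)^2$. Proposition~\ref{pr:en} then yields
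\[
\|\vec\e(t)\|_\HH^2\lesssim\big(\delta+t^{\frac13}+t^\kappa\big)\lambda(t)^2.
\]
We fix $\delta$ small, and then $T_1$ small. This gives $\|\vec\e\|_\HH\le\frac12\lambda$ on $[t_0,T^*]$.

\textbf{Step 3.} Transversality. By \eqref{mod}, the last term of \eqref{floq} is $O(t)$, which is $o(t^\kappa)$. So by \eqref{gap}, at any time in $[t_0,T^*]$ where $|\zeta^\pm|=t^\kappa$,
\[
\pm\frac{\dd}{\dd s}\big(t^{-2\kappa}|\zeta^\pm|^2\big)\ge2c_*-o(1)>0.
\]
At a time where the bound on $a^\pm$ in \eqref{boot} is an equality, \eqref{eqa} gives
\[
\pm\frac{\dd}{\dd t}|a^\pm|\ge ct^{\frac\kappa2}-Ct^\kappa,\qquad\text{while}\qquad\frac{\dd}{\dd t}\big(\lambda t^{\frac\kappa2}\big)=O\big(bt^{\frac\kappa2}\big).
\]
Take $T_1$ small. The bounds on $\zeta^-$ and $a^-$ are strict at $t_0$, so they remain strict on $[t_0,T^*]$. If the bound on $\zeta^+$ or on $a^+$ becomes an equality, it is crossed transversally at that time.

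\textbf{Step 4.} Topological argument. We conclude as in \cite{CMM}. Suppose that $T^*<T$ for every $(\mathbf a,\mathbf z)\in\mathcal B$. By Steps 2 and 3, $T^*$ is the first time at which
\[
\big(\lambda^{-1}t^{-\frac\kappa2}a^+,\ t^{-\kappa}\zeta^+\big)\in\partial\mathcal B.
\]
By transversality and the continuity of the flow, $T^*$ is continuous on $\mathcal B$. By \eqref{init}, $T^*=t_0$ on $\partial\mathcal B$. The value of the above pair at $T^*$ therefore defines a continuous map $\mathcal B\to\partial\mathcal B$ which is the identity on $\partial\mathcal B$. This contradicts Brouwer's theorem. Hence $T^*=T$ for some $(\mathbf a,\mathbf z)$, which proves Proposition~\ref{pr:unif}. \qed

\end{document}
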